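\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\Cn}{\mathcal C}
\newcommand{\Pm}{\mathcal P}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Xv}{\mathcal X}
\newcommand{\bn}{\bar\nabla}
\begin{document}

\begin{center}
{\bf\Large Kinetics of Scalar Charged Particles in an Arbitrary Gravitational Field. Regularity of Solutions at the Change of Sign of the Effective Mass.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf keywords}: Relativistic Kinetics, Scalar Interaction of Particles, Negative Masses, Cauchy Problem, Global Regularity.

\begin{abstract}
The kinetic theory of scalar charged particles admits effective masses of either sign, but its Hamilton function is singular where the sign changes. We prove that the collisionless theory with self-consistent scalar fields remains smooth through such changes. On any globally hyperbolic four-dimensional spacetime, for any number of particle sorts and scalar fields, smooth compactly supported data of any size generate a unique smooth solution, which exists until the mass and the momentum of some particle vanish simultaneously. Momenta and field strengths stay bounded up to that instant. In particular, axisymmetric data whose particles have nonzero angular momentum generate global solutions, whatever the signs of the masses. An exact solution shows that the exceptional event can destroy smoothness.
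\end{abstract}

\section{Introduction}

In \cite{I} Ignat'ev extended the relativistic kinetic theory of scalar charged particles to several scalar fields and to effective masses $m_*=m_0+\sum q_r\Phi_r$ of either sign. He showed that the formulas for the macroscopic means do not depend on this sign. The kinetic and field equations were obtained in \cite{II}, and homogeneous collisionless solutions in \cite{III}. However, the Hamilton function of \cite{I} contains $m_*^{-1}$. A mass which takes both signs must vanish somewhere, and there the particles move at the speed of light. These works do not establish that the equations determine the evolution through such points, and the recent treatment \cite{Casado} assumes that the mass vanishes nowhere.

The closest existence theorems concern Minkowski space and nonzero masses. For a related Vlasov--Klein--Gordon system, weak solutions under a size restriction and a continuation criterion were obtained in \cite{KRST}. Calogero \cite{Calogero} proved global regularity for the Nordstr\"om--Vlasov system, which corresponds to the nonadditive mass $m_*=e^\Phi$. Global regularity for the Vlasov--Maxwell system with a positive mass was proved recently in \cite{OpenAI}. These regularity arguments use the fact that bounded momenta keep the velocities away from the light cone, which fails at $m_*=0$. For massless particles, zero momentum is a known obstruction to classical solvability \cite{Bigorgne}.

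In this article we prove that, for the system of \cite{I,II} with classical (non-phantom) fields in an arbitrary given gravitational field, the simultaneous vanishing of mass and momentum is the only obstruction. We know of no published large-data regularity theorem for a scalar-coupled Vlasov system with a vanishing mass, or on a general curved spacetime.

We use the integration by parts of Glassey and Strauss \cite{GS}, the cone flux as in \cite{Jorgens,Calogero}, Pallard's change of variables \cite{Pallard} and velocity averaging \cite{DL}. The gain from integrating the field along the receiving particle goes back to \cite{KS}. A total derivative identity for the force between two particles is central in \cite{OpenAI}. The two new steps are a bound on the field flux near the zeros of the mass (Section \ref{zero}) and an identity for the \emph{tidal} force which stays integrable when both particles reach the speed of light (Section \ref{pair}).

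\section{The Self-Consistent Model}

\subsection{The Equations of Motion}

Let $(X,g)$ be a smooth globally hyperbolic spacetime of signature $(+,-,-,-)$. We write $X=\mathbb R\times\Sigma$, where the levels of $t$ are spacelike Cauchy surfaces and the $t$-lines are orthogonal to them \cite{BS}. Let $U$ be the future unit normal. Norms of tensors refer to the Riemannian metric $2U\otimes U-g$.

There are $n$ real fields $\Phi=(\Phi_1,\dots,\Phi_n)$ and finitely many particle sorts $A$, with charges $q_A\in\mathbb R^n$ and mass surfaces
\begin{equation}
(P,P)=m_A^2+\nu_A^2,\qquad m_A=m_A^0+q_A\cdot\Phi .
\end{equation}
The theory of \cite{I} is the case $\nu_A=0$. We allow constants $\nu_A\ge0$ since they also serve as a regularization. The index $A$ is usually omitted.

In place of the Hamilton function $H$ of \cite{I} we use $K=\frac12[(P,P)-m^2-\nu^2]$, which equals $mH$ at $\nu=0$ (cf.\ \cite{II}). Its parameter $\lambda$ satisfies $ds=m\,d\lambda$ in that case, and the canonical equations are
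\begin{equation}\label{mot}
x'=P,\qquad \nabla_PP=m\nabla m ,
\end{equation}
where a prime is $d/d\lambda$. Let $\Xv$ be the corresponding vector field on the future mass surface. Let $p$ be the spatial momentum and $E=(U,P)=(|p|^2+m^2+\nu^2)^{1/2}$. The mass surface is smooth except at its \emph{vertex} $E=0$. Since $d\lambda$ is comparable to $dt/E$ on compact sets, \eqref{mot} gives
\begin{equation}\label{dE}
|dE^2/dt|\le C(E^2+|m|\,|\nabla\Phi|).
\end{equation}
The flow preserves $dX\,dP_0$, where $dP_0=d^3p/E$ in an orthonormal frame. So if $\Xv f=0$, then
\begin{equation}\label{mu}
f\,dX\,dP_0=d\mu\,d\lambda ,
\end{equation}
where $d\mu=f\,d^3x\,d^3p|_{t=0}$ counts trajectories.

\subsection{The Cauchy Problem}

The collisionless system is
\begin{equation}\label{sys}
\begin{gathered}
\Xv_Af_A=0,\qquad \Box\Phi=-S,\\
S=W'(\Phi)+\sum_Aq_Am_AV_A,\qquad V_A=\int f_A\,dP_0 .
\end{gathered}
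\end{equation}
Here $W$ is a polynomial of degree at most four with $W\ge0=W(0)$, and $W'$ is its gradient. A quadratic $W$ gives the equations of \cite{II} for classical fields, numerical factors being absorbed in $f_A$. Higgs potentials are included after a shift of $\Phi$.

We call a solution on $[0,T)$ \emph{regular} if it is smooth, has compact support on each $[0,T']$ with $T'<T$, and satisfies $E>0$ on the supports of the $f_A$. No condition is imposed on the signs or the zeros of the masses.

\begin{theorem}\label{main}
Let $\Phi$, $\partial_t\Phi$ and $f_A\ge0$ be given at $t=0$, smooth and compactly supported, with $E>0$ on the supports of the $f_A$. Then \eqref{sys} has a unique maximal regular solution, on $[0,T)$. If $T<\infty$, then:

{\rm(i)} $\Phi$, $\nabla\Phi$ and the energies $E$ on the supports are bounded on $[0,T)$;

{\rm(ii)} along some trajectory in the support of some $f_A$ we have $E\to0$ as $t\to T$. Thus $\nu_A=0$, and both $m_A$ and $P$ tend to zero.
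\end{theorem}

Sections 3--5 contain the proof, and Section 6 its consequences.

\subsection{The Local Theory}\label{local}

Let $E\ge E_0>0$ on the supports, and modify $E$ smoothly where $E<E_0/2$. The kinetic equation is then a transport equation for $f(t,x,p)$ whose coefficients are smooth functions of $t,x,p,\Phi,\nabla\Phi$. The source $S$ contains no derivatives. So none are lost in the energy estimates for
$\mathcal E_k=\|f\|_{H^k}+\|\Phi\|_{H^{k+1}}+\|\partial_t\Phi\|_{H^k}$,
and Moser's product and commutator inequalities give
\[
\mathcal E_k(t)\le C_k\mathcal E_k(0)+C_k\int_0^t(1+\mathcal E_k)\,dt' .
\]
The constant is controlled by $E_0$, the size of the supports and $\|f\|_{C^1}+\|\Phi\|_{C^2}$. Differences of solutions obey a linear estimate in $\mathcal E_0$. The usual iteration with $k\ge5$ gives local existence, uniqueness and continuous dependence on the $\nu_A$, in $C^\infty$ on compact time intervals. It also shows that a solution extends beyond $T$ if $\|f\|_{C^1}+\|\Phi\|_{C^2}$ is bounded and $E$, $1/E$ are bounded on the supports.

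From now on $T<\infty$. By finite propagation speed the solution is supported in a fixed compact part of $X$, and we work in a compact neighbourhood of it. Fix a small $\tau>0$, put $t_0=T-2\tau$, and take $T'\in(T-\tau,T)$. All estimates are made for $t\le T'$, with two kinds of constants:
\begin{itemize}
\item $C$, and the constants in $\lesssim$ and $\simeq$, depend on $T$, the geometry, the model and the initial data, but not on $\tau$;
\item $C_*$ may also depend on $\tau$ and on norms of the solution on $[0,T-\tau]$.
\end{itemize}
No constant depends on $T'$ or on a lower bound for the $\nu_A$. We may therefore assume $\nu_A>0$: otherwise we increase the $\nu_A$ slightly, estimate the perturbed solution on $[0,T']$, and pass to the limit. All trajectories are then timelike, which justifies the integrations by parts below.

\section{The Retarded Fields}

\subsection{The Geometry of the Light Cone}

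For $t_0\le t(z)\le T'$ we parametrize the past cone of $z$ by
\[
y=\exp_z(-r\ell),\qquad \ell=U(z)+\omega,\qquad \omega\in S^2,\quad 0\le r\le r_0 .
\]
Here $r_0$ is small and independent of $\tau$, and $\ell$ is parallel transported to $y$. Then $t(z)-t(y)\simeq r$, so $r\lesssim\tau$ where $t(y)\ge t_0$. Let $\Omega(z,y)$ be half the squared geodesic interval. On the cone
\[
\nabla_z\Omega=r\ell,\qquad \nabla_y\Omega=-r\ell,\qquad \delta(\Omega)\,dy\simeq r\,dr\,d\omega ,
\]
where $dy$ is the spacetime volume. Off the cone we put $r=(\nabla_z\Omega,U(z))$. The distributions $\delta(\Omega)$ and $\theta(\Omega)$ always refer to the past cone. We write
\[
\|u\|_\Cn^2=\int_{r\le r_0}u^2r^2\,dr\,d\omega,\qquad
\Cn_\rho[u]=\int_{r\le\rho,\ t(y)\ge t_0}u\,r\,dr\,d\omega,\qquad \Cn=\Cn_{r_0}.
\]
Let $\bn$ be the Euclidean gradient in the ball of vectors $r\omega$. It is equivalent to the collection of derivatives tangent to the cone.

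For a momentum $P$ at $y$ put $a=(\ell,P)$. Decompose $P=\hat E\ell+\hat aU+P^\perp$, with $P^\perp$ orthogonal to $\ell$ and $U$. The mass surface equation and spherical coordinates $(|p|,\cdot\,,\varphi)$ with axis along $\ell$ give
\begin{equation}\label{dec}
|\hat E|\lesssim E,\quad \hat a\simeq a,\quad m^2+|P^\perp|^2+a^2\lesssim Ea,\quad dP_0\simeq dE\,da\,d\varphi .
\end{equation}
In particular, $m'=P^i\partial_im$ satisfies
\begin{equation}\label{mp}
|m'|\lesssim E|\ell m|+\sqrt{Ea}\,|\bn m|+a|\nabla m| .
\end{equation}

Consider a \emph{source} trajectory $y(\lambda_1)$ and a \emph{receiver} trajectory $z(\lambda_2)$, of any sorts. Write $\partial_j=\partial/\partial\lambda_j$ for $j=1,2$, and put
\[
\alpha=-\partial_1\Omega,\qquad \beta=\partial_2\Omega,\qquad \kappa=\partial_2\alpha=-\partial_1\beta .
\]
On the cone $\alpha=ra$ and $\beta=rb$, where $a=(\ell,P_1)$ and $b=(\ell,P_2)$. Note that $b$ does not depend on $r$.

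Differentiate the identities $(\nabla_y\Omega)^2=(\nabla_z\Omega)^2=2\Omega$. This shows that each of the bounded forms $\nabla_y\nabla_y\Omega$, $\nabla_z\nabla_z\Omega$, $-\nabla_z\nabla_y\Omega$ reduces to the scalar product with $\ell$ when one argument is $\ell$. Substituting the decomposition \eqref{dec} and using \eqref{mot}, we obtain on the cone
\begin{equation}\label{null}
\begin{gathered}
|\partial_1\alpha|\lesssim E_1a+r|m_1||\ell m_1|,\qquad
|\partial_2\beta|\lesssim E_2b+r|m_2||\ell m_2|,\\
|\kappa|\lesssim E_2a+E_1b .
\end{gathered}
\end{equation}

\subsection{The Energy Flux}

Consider the tensor
\[
T^{ik}=\nabla^i\Phi\cdot\nabla^k\Phi+g^{ik}\Bigl[W+\tfrac12|\Phi|^2-\tfrac12(\nabla\Phi,\nabla\Phi)\Bigr]+\sum_A\int P^iP^kf_A\,dP_0 .
\]
It obeys the dominant energy condition. By \eqref{mot} and \eqref{sys}, $\nabla_kT^{ik}=\Phi\cdot\nabla^i\Phi$. Contraction with $U_i$ and Gronwall's lemma bound the energy on each slice, and then the flux through each cone. Also $\|f\|_\infty$ and the particle numbers are conserved, and $|m|\le E$. Hence
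\begin{equation}\label{en}
\|\Phi(t)\|_{H^1}+\|\partial_t\Phi(t)\|_{L^2}+\|S(t)\|_{L^1}\le C .
\end{equation}
The flux controls $\bn\Phi$, $\Phi$ and $F^{1/2}$ in $\|\cdot\|_\Cn$, where $F=\int fEa\,dP_0$. The Hardy and Sobolev inequalities in the ball then give
\begin{equation}\label{flux}
\|Y\|_\Cn+\|\Phi/r\|_\Cn+\||\Phi|^2\|_\Cn+\|F^{1/2}\|_\Cn\le C,\qquad Y=|\bn m|+|m|/r .
\end{equation}
In the same way, a function $u$ with zero initial data satisfies
\begin{equation}\label{lin}
\|\bn u\|_\Cn+\|u/r\|_\Cn\lesssim\|\Box u\|_{L^2(dy)} .
\end{equation}

\subsection{The Retarded Potentials and Their Gradients}

By the Hadamard construction \cite[Section 2.5]{BGP}, the retarded kernel of $\Box$ in a small domain is $G_0\delta(\Omega)+G_1\theta(\Omega)+G_2$. Here $G_0>0$ and $G_1$ are smooth, and $G_2\in C^2$.

Let $\zeta(t)$ be a cutoff which vanishes for $t\le t_0$, equals $1$ for $t\ge T-\tau$, and has $|\nabla\zeta|\lesssim1/\tau$. On the relevant part of the cone $|\nabla\zeta|\lesssim1/r$. Then
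\begin{equation}\label{ret}
\Phi(z)=\Phi^0(z)-\int[G_0\delta(\Omega)+G_1\theta(\Omega)]\,\zeta S\,dy,\qquad \|\Phi^0\|_{C^2}\le C_* .
\end{equation}
Indeed, $\Phi^0$ consists of the linear wave generated by the initial data and by $(1-\zeta)S$, and of the $G_2$ term, which is bounded by \eqref{en}.

There are two ways to differentiate such integrals. In normal coordinates centred at $z$, neither $\Omega$ nor $r$ depends on $z$. This gives the \emph{transfer rule}: if $c(z,y)$ is smooth and $\chi$ depends on $r$ alone, then $\nabla_z\int\chi\,c\,\delta(\Omega)S\,dy$ is a finite sum of integrals of the same form. They have the same $\chi$, other smooth $c$, and $S$ or a first derivative of $S$ as source. The same holds for $\theta(\Omega)$.

The second way uses $\Xv\delta(\Omega)=-\alpha\,\delta'(\Omega)$. Let $\psi$ be a smooth function on the mass surface with compact support in $P$. Let $c$ be smooth, supported in $r\le\rho$, $t(y)\ge t_0$, with $|c|+r|\nabla c|\lesssim1$. For a bounded vector $e$ at $z$ put $\tilde c=c\,e^i\partial\Omega/\partial z^i$. By invariance of $dy\,dP_0$,
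\[
\iint\tilde c\,m\psi\,\delta'(\Omega)\,dP_0\,dy=\iint\Xv\Bigl(\frac{\tilde c\,m\psi}{\alpha}\Bigr)\delta(\Omega)\,dP_0\,dy .
\]
The tip gives no contribution: a cutoff at $r\sim\rho'$ preserves the bounds on $c$, and by the transfer rule the gradient of the removed part tends to zero with $\rho'$.

We have $|\tilde c|\lesssim r$ and $|\Xv\tilde c|\lesssim E$. From \eqref{dec}--\eqref{null},
\[
\Bigl|\Xv\frac{\tilde c\,m}{\alpha}\Bigr|\lesssim\frac{E|m|}{ra}+\frac{|m'|}{a}+\frac{m^2|\ell m|}{a^2}\lesssim\frac EaY+|\nabla m| .
\]
The term with $\nabla_zc$ obeys the same bound. Thus
\begin{multline}\label{GS}
\Bigl|\nabla_z\iint c\,\delta(\Omega)\,m\psi\,dP_0\,dy\Bigr|\\
\lesssim\Cn_\rho\Bigl[\int\Bigl\{|\psi|\Bigl(\frac EaY+|\nabla m|\Bigr)+\frac{|m|}a|\Xv\psi|\Bigr\}dP_0\Bigr].
\end{multline}

\section{The Bounds on the Momenta and the Fields}

Let $\Pm$ be the largest energy on the supports for $t\le T'$ plus a large constant $C_*$, and let $J=\ln\Pm$.

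\subsection{The Amplitude of the Fields}

For $s\ge1/\Pm$, by \eqref{dec} the set $\{Ea\le s,\ E\le\Pm\}$ has $dP_0$-measure at most
$C\int_0^\Pm\min(E,s/E)\,dE\lesssim sJ$.
Hence $V\lesssim sJ+F/s$. The choice $s=1/\Pm+\sqrt{F/J}$ gives $V\lesssim1+\sqrt{JF}$. By \eqref{flux},
\[
\Cn[|m|V]\le\|m/r\|_\Cn\|V\|_\Cn\lesssim J^{1/2},\qquad
\Cn[|W'|]\lesssim\|\Phi/r\|_\Cn\|1+|\Phi|^2\|_\Cn\lesssim1 .
\]
Since $\Pm$ is large, \eqref{ret} yields
\begin{equation}\label{amp}
|\Phi|+|m|\lesssim J^{1/2}\qquad(0\le t\le T').
\end{equation}

\subsection{The Flux Near the Zeros of the Mass}\label{zero}

As $a\gtrsim m^2/E$, the integration of $1/a$ in \eqref{GS} produces the factor
\[
\Lambda=\Lambda(m)=\ln(2+\Pm/|m|),
\]
which is unbounded at a change of sign. We show that little flux passes where $m$ is very small.\footnote{The derivatives of $m$ along a cone or a curve vanish almost everywhere on $\{m=0\}$. Their products with $\Lambda$ are taken to be zero there.}

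We use the following averaging lemma \cite{DL}. If $u,u_0,u_1\in L^2$ are supported in a fixed ball in $v$, and
$(\partial_t+v\cdot\nabla_x)u=u_0+\nabla_v\cdot u_1$, then the $H^{1/4}(\mathbb R^4)$ norm of $\int u\,dv$ is at most a constant times the sum of their $L^2$ norms.

Let $\chi$ be a cutoff equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$, and let $0<\eta<1$. Work in a chart, and replace $p$ by the coordinate velocity $v=dx/dt$ in the region $|m|\ge\eta/2$. The Jacobian is comparable to $E^5/(m^2+\nu^2)$. So the density $\tilde f$ defined by $\tilde f\,d^3v=f\,d^3p$ is $O(\Pm^5\eta^{-2})$. Put
\[
w=\zeta_\eta\,[1-\chi(m/\eta)]\,m/P^t .
\]
Here $\zeta_\eta$ is an element of a partition of unity in $x$, multiplied by a time cutoff which acts within distance $\eta$ of $t=0$ and $t=T'$. With a dot for $d/dt$ along trajectories, \eqref{mot} gives
\[
(\partial_t+v\cdot\nabla_x)(w\tilde f)=\dot w\tilde f-\nabla_v\cdot(\dot v\,w\tilde f),\qquad
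|w|\lesssim1,\quad|\dot w|+|\dot v|\lesssim\frac{1+|\nabla\Phi|}{\eta}.
\]
By \eqref{en} and the lemma, $\zeta_\eta[1-\chi(m/\eta)]mV$ has $H^{1/4}$ norm $O(\Pm^5\eta^{-3})$. So has $\zeta_\eta W'(\Phi)$, by \eqref{en} and \eqref{amp}. Since $V\lesssim\Pm^2$, the rest of $S$ has $L^2$ norm $O(\Pm^3\eta^{1/2})$.

Mollify the $H^{1/4}$ part at the scale $\eta^{14}$. Then $S=S^\sharp+S^\flat$ with
\[
\|S^\sharp\|_{H^3}\lesssim\Pm^5\eta^{-45},\qquad \|S^\flat\|_{L^2}\lesssim\Pm^5\eta^{1/2}.
\]
Solve the wave equation for each part, assigning the initial data to the first. By the linear energy estimates and \eqref{lin}, $m=m^\sharp+m^\flat$ with
\[
\|m^\sharp\|_{C^2}\lesssim\Pm^5\eta^{-45},\qquad \|\bn m^\flat\|_\Cn\lesssim\Pm^5\eta^{1/2}.
\]

Let $[m]_\varepsilon$ be the truncation of $m$ to $[-\varepsilon,\varepsilon]$. In the ball $r\le r_0$ we have $|\bn^2m^\sharp|\lesssim\|m^\sharp\|_{C^2}/r$. An integration by parts, including its boundary term, gives
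\[
\Bigl|\int_{|m|<\varepsilon}\bn m\cdot\bn m^\sharp\Bigr|=\Bigl|\int\bn[m]_\varepsilon\cdot\bn m^\sharp\Bigr|\lesssim\varepsilon\,\Pm^5\eta^{-45}.
\]
We estimate the product with $\bn m^\flat$ by the Cauchy--Schwarz inequality and choose $\eta=\varepsilon^{1/46}$. Then
\[
\|Y\,1_{|m|<\varepsilon}\|_\Cn^2\lesssim\Pm^{10}\varepsilon^{1/46}\qquad(0<\varepsilon<1).
\]
Where $|m|\ge\Pm^{-920}$ we have $\Lambda\lesssim J$ and use \eqref{flux}. Elsewhere we sum the last bound over dyadic values of $|m|$. Thus
\begin{equation}\label{YL}
\|Y\Lambda\|_\Cn\lesssim J .
\end{equation}

\subsection{The Momenta}

Let $\Pi(t)$ be $J$ plus the largest energy on the supports up to time $t$. By \eqref{dec} and \eqref{amp},
\[
\int\frac Ea f\,dP_0\lesssim\Pi^2\Lambda,\qquad V+|W''|\lesssim\Pi^2 .
\]
Differentiate \eqref{ret}. For the $\delta$-term we use \eqref{GS} with $\psi=f$, and the transfer rule for $W'$. The gradient of the $\theta$-term is at most $C\,\Cn[|S|]+C\|S\|_{L^1}\lesssim J^{1/2}$. Hence, with a sum over sorts understood,
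\begin{equation}\label{grad}
|\nabla\Phi(z)|\le C_*J+C\,\Cn\bigl[\Pi^2Y\Lambda+\Pi^2|\nabla\Phi|\bigr],
\end{equation}
where $\Pi$ is taken at the retarded time $t(y)$.

For $k\ge1$ let $Q$ be the maximum of $e^{-k(t-t_0)}\Pi(t)^2$ on $[t_0,T']$, and put $Q_t=Qe^{k(t-t_0)}$. We integrate along a receiver trajectory from $t_0$ to $t$. By \eqref{amp} and \eqref{YL},
\[
\int|m_2|\,\Cn[\Pi^2Y\Lambda]\,dt'\lesssim J^{3/2}\int\Bigl(\int\Pi^4dr\,d\omega\Bigr)^{1/2}dt'\lesssim J^{3/2}k^{-3/2}Q_t .
\]
For the second term, $\int|m_2|\,\Cn[\Pi^2|\nabla\Phi|]\,dt'\le(I_1I_2)^{1/2}$, where
\[
I_1=\iiint\frac b{E_2}\Pi^2|\nabla\Phi|^2r^2\,dr\,d\omega\,dt',\qquad
I_2=\iiint m_2^2\frac{E_2}b\Pi^2\,dr\,d\omega\,dt' .
\]
The receiver crosses the future cone of a point $y$ at most once, so $\int\beta\,\delta(\Omega)\,d\lambda_2\le1$. By \eqref{en},
\[
I_1\lesssim\int_{t_0\le t(y)\le t}\Pi^2|\nabla\Phi|^2dy\lesssim Q_t/k .
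\]
Next, $\int E_2\,d\omega/b\lesssim\Lambda(m_2)$, and $m_2^2\Lambda(m_2)\lesssim J^2$ by \eqref{amp}. So $I_2\lesssim J^2Q_t/k^2$. Inserting these bounds in \eqref{dE}, we find
\[
Q\le C_*J^2+C\bigl(k^{-1}+J^{3/2}k^{-3/2}\bigr)Q .
\]
For $k=C_1J$ with $C_1$ large, the last term is absorbed. Therefore
\[
\Pm^2\le C_*J^2e^{2k\tau}=C_*(\ln\Pm)^2\,\Pm^{2C_1\tau}.
\]
The constant $C_1$ does not depend on $\tau$. We choose $\tau\le1/(2C_1)$ and obtain $\Pm\le C_*$.

Now \eqref{amp} bounds $\Phi$. By \eqref{YL} and \eqref{grad}, $|\nabla\Phi|\le C_*(1+\Cn[|\nabla\Phi|])$, and Gronwall's lemma bounds $\nabla\Phi$. Thus part (i) of Theorem \ref{main} holds.

\section{The Derivatives of the Distribution Function}

Suppose now that $E\ge E_0>0$ on the supports for $t<T$. In this section $C$ may also depend on $E_0$ and on the bounds just obtained, and a smaller $\tau$ will be chosen. Let $N$ be the maximum of $|\nabla_{t,x,p}f|$ for $t\le T'$ plus a large constant $C_*$, and let $L=\ln N$.

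\subsection{A Polynomial Bound on the Second Derivatives}

Let $\Phi_\rho$ be the retarded integral in \eqref{ret} with the extra factor $\chi(r/\rho)$. In a chart, at fixed $p$,
\[
\partial_i(\zeta S)=\zeta\sum_Aq_Am_A\int\partial_if_A\,dP_0+S_i,\qquad |S_i|+|\nabla S_i|\le C_*(N+|\nabla^2\Phi|).
\]
The function $\psi=\partial_if$ satisfies $|\psi|\le N$ and $|\Xv\psi|\lesssim N(1+|\nabla^2\Phi|)$.

To estimate $\nabla^2\Phi_\rho$ we transfer one derivative to the source. For the second derivative of the $\delta$-term we use \eqref{GS} on $\psi$, and the transfer rule on the remaining sources. In the $\theta$-term we differentiate the kernel. We have $\int|m|a^{-1}dP_0\lesssim1$ on bounded momenta, and $\Cn_\rho[Y\Lambda]\lesssim\rho^{1/2}$ by \eqref{YL}. This gives
\begin{equation}\label{near}
|\nabla^2\Phi_\rho|\le C_*N\bigl(\rho^{1/2}+\Cn_\rho[|\nabla^2\Phi|]\bigr).
\end{equation}

Put $\Theta=(1+|\nabla^2\Phi|^2)^{1/2}$. For $\rho=r_0$ the cutoff has no effect, so $\Theta\le C_*N(1+\Cn[\Theta])$. One iteration gives $\Theta\le C_*N^2(1+\Cn[\Cn[\Theta]])$.

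Let $\Box u=\Theta$ with zero data at $t_0$. As $G_0>0$, we have $\Cn[\Theta]\lesssim|u|+\|\Theta\|_{L^1}$, and \eqref{lin} gives $\Cn[\Cn[\Theta]]\lesssim\|\Theta\|_{L^2}$. Since $|\nabla S|\lesssim N$, the $H^2$ energy estimate gives $\|\Theta\|_{L^2}\le C_*N$. Hence $\Theta\le C_*N^3\le N^4$. From now on $\rho=N^{-4}$. Then, by \eqref{near},
\begin{equation}\label{poly}
|\nabla^2\Phi|\le N^4,\qquad |\nabla^2\Phi_\rho|\le1 .
\end{equation}

Let a dot denote the derivative along a trajectory or along a cone generator, in $t\ge t_0$. The parameter interval has length $O(\tau)$, and $|\dot m|\lesssim1$, $|\ddot m|\lesssim N^4$. Integration by parts gives
\[
\int_{|m|<\varepsilon}\dot m^2=\int\dot m\,([m]_\varepsilon)^{\boldsymbol\cdot}\lesssim\varepsilon N^4,
\qquad\text{so}\qquad \int_{|m|<\varepsilon}|\dot m|\lesssim\varepsilon^{1/2}N^2 .
\]
We use $\Lambda\lesssim L$ where $|m|\ge N^{-8}$ and sum dyadically elsewhere. Thus
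\begin{equation}\label{line}
\int|m_2'|\Lambda(m_2)\,d\lambda_2+\sup_\omega\int|\ell m|\Lambda(m)\,dr\lesssim1+\tau L .
\end{equation}

\subsection{The Tidal Interaction of Two Particles}\label{pair}

Fix a receiver trajectory and two vectors $e,e'$ of a parallel frame along it. We need the quantity $m_2\nabla^2\Phi(e,e')$. It remains to treat the part of \eqref{ret} with the factor $1-\chi(r/\rho)$. The second derivative of its kernel, including $\zeta$, is
\begin{equation}\label{ker}
c\,\delta''(\Omega)+c_1\delta'(\Omega)+c_0\delta(\Omega)+c_{-1}\theta(\Omega).
\end{equation}
The coefficients are supported in $r\ge\rho/2$ and satisfy
\[
\begin{gathered}
|c|+r|\partial_1c|+r|\partial_2c|+r^2|\partial_1\partial_2c|\lesssim r^2,\\
|c_1|+r|\partial_1c_1|\lesssim1,\qquad |c_0|+|c_{-1}|\lesssim r^{-2}.
\end{gathered}
\]
By \eqref{mu}, the field of the particles is an integral over source trajectories. Let us compute the contribution of one of them to the leading term.

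Put $w_1=m_1/\alpha$, $w_2=m_2/\beta$ and $u=\alpha^{-1}\partial_1(cw_1)$. Two integrations by parts give
\[
I\equiv m_2\int c\,m_1\delta''(\Omega)\,d\lambda_1=\frac{m_2}\alpha\,\partial_1u ,
\]
evaluated at the retarded point. The total derivative along the receiver is $D=\partial_2+(\beta/\alpha)\partial_1$, so $I=w_2(D-\partial_2)u$. Further,
\[
Dw_2=\partial_2w_2+\frac\kappa\alpha w_2,\qquad
\partial_2u=-\frac\kappa\alpha u+\frac1\alpha\partial_1\Bigl(w_1\partial_2c-\frac{c\kappa m_1}{\alpha^2}\Bigr).
\]
The terms $\kappa uw_2/\alpha$ cancel, and
\[
I=D(w_2u)-u\,\partial_2w_2-\frac{w_2}\alpha\partial_1(w_1\partial_2c)+\frac\beta\alpha h_1 ,
\]
where we use the notation
\[
h=\frac{c\kappa m_1m_2}{\alpha^2\beta^2},\qquad h_1=\beta^{-2}\partial_1(\beta^2h),\qquad h_2=\alpha^{-2}\partial_2(\alpha^2h).
\]

The last term of $I$ is too singular when $a\ll b$. But $h_1=\partial_1h-2\kappa h/\beta$ and $h_2=\partial_2h+2\kappa h/\alpha$, so $Dh=h_2+(\beta/\alpha)h_1$. With the weight $\vartheta=\beta/(\alpha+\beta)$ this gives $(\beta/\alpha)h_1=\vartheta Dh+\vartheta(h_1-h_2)$. We arrive at the exact identity
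\begin{equation}\label{id}
I=D(w_2u+\vartheta h)-u\,\partial_2w_2-\frac{w_2}\alpha\partial_1(w_1\partial_2c)+\vartheta(h_1-h_2)-hD\vartheta .
\end{equation}

To estimate its terms, put
\[
\Dd_1=\frac{|m_1'|}a+\frac{|m_1|}{ra^{3/2}},\qquad \Dd_2=\frac{|m_2'|}b+\frac{|m_2|}{rb^{3/2}} .
\]
Now $a,b,r\lesssim1$, and \eqref{dec} and \eqref{null} give
\[
|\partial_1\alpha|\lesssim\sqrt a,\qquad|\partial_2\beta|\lesssim\sqrt b,\qquad|\kappa|\lesssim a+b .
\]
Also $|\partial_1\kappa|+|\partial_2\kappa|\lesssim1$, since the accelerations \eqref{mot} are bounded. It follows that
\[
\begin{gathered}
\alpha|u|\lesssim r\Dd_1,\qquad |\partial_1(w_1\partial_2c)|\lesssim\Dd_1,\qquad |w_2|\lesssim\Dd_2,\qquad|\partial_2w_2|\lesssim\Dd_2/r,\\
|h|\lesssim\frac{(a+b)|m_1m_2|}{r^2a^2b^2},\qquad
|h_1|\lesssim\frac{|m_2|}{r^2b^2}\Bigl(\frac{a+b}a\Dd_1+\frac{|m_1|}{a^2}\Bigr).
\end{gathered}
\]
Since $\alpha\vartheta=rab/(a+b)$ and $a+b\ge\sqrt{ab}$, we get $\alpha\vartheta|h_1|\lesssim\Dd_1\Dd_2$. The same holds for $h_2$ by symmetry. Finally,
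\[
|\alpha D\vartheta|=\vartheta(1-\vartheta)\Bigl|\frac\alpha\beta\partial_2\beta-\frac\beta\alpha\partial_1\alpha-2\kappa\Bigr|
\lesssim\frac{ab}{a+b}\bigl(a^{-1/2}+b^{-1/2}\bigr),
\]
so $\alpha|hD\vartheta|\lesssim\Dd_1\Dd_2$.

The $c_1$ and $c_0$ terms of \eqref{ker} contribute $m_2\alpha^{-1}\partial_1(c_1w_1)$ and $m_2c_0w_1$. Both are $O(\Dd_1\Dd_2/\alpha)$. Thus the first three terms of \eqref{ker} give, for one source particle,
\begin{equation}\label{one}
D\mathcal B+\mathcal Z,\qquad \mathcal B=w_2u+\vartheta h,\qquad
\alpha|\mathcal B|\lesssim\frac{|m_2|}b\Dd_1,\qquad\alpha|\mathcal Z|\lesssim\Dd_1\Dd_2 .
\end{equation}

\subsection{The Summation Over the Sources}

By \eqref{mu}, for any function $\psi$ evaluated at the retarded point,
\[
\int\frac{|\psi|}\alpha\,d\mu=\iint|\psi|\,f\,\delta(\Omega)\,dP_0\,dy .
\]
The momenta are bounded, $a\gtrsim m_1^2$, $b\gtrsim m_2^2$ and $E_2\ge E_0$. So \eqref{dec} and \eqref{mp} give
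\[
\int\Dd_1f\,dP_0\lesssim|\ell m|\Lambda+\frac1r,\qquad
\int\frac{d\omega}b\lesssim\Lambda(m_2),\qquad\int\frac{|m_2|}{b^{3/2}}\,d\omega\lesssim1 .
\]
We integrate first in $r$, using \eqref{line} and $\ln(1/\rho)=4L$, and then in $\omega$:
\begin{align*}
\int|\mathcal B|\,d\mu&\lesssim\int\frac{|m_2|}b\,d\omega\int(r|\ell m|\Lambda+1)\,dr\lesssim1+\tau L,\\
\int|\mathcal Z|\,d\mu&\lesssim\int d\omega\int_{r\ge\rho/2}(r|\ell m|\Lambda+1)\,\Dd_2\,dr
\lesssim(1+\tau L)|m_2'|\Lambda(m_2)+L .
\end{align*}
By \eqref{line} again, the integral of the last expression over $\lambda_2$ is $O(\tau L^2+L)$. The $c_{-1}$ term is bounded.

It remains to consider the source $\zeta W'(\Phi)$, whose gradient is bounded by $C_*$. We transfer one derivative to it and apply the other to the kernel. The only term not bounded directly has a kernel $\hat c\,\delta'(\Omega)$ with $|\hat c|\lesssim r$ and $|\partial_2\hat c|\lesssim1$. At fixed $y$,
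\[
m_2\hat c\,\delta'(\Omega)=\partial_2[\hat cw_2\delta(\Omega)]-\partial_2(\hat cw_2)\,\delta(\Omega),
\]
with $|\hat cw_2|\lesssim|m_2|/b$ and $|\partial_2(\hat cw_2)|\lesssim\Dd_2$. This gives the derivative of a function bounded by $C_*$, and a remainder at most $C_*(1+|m_2'|\Lambda(m_2))$.

Thus, taking \eqref{ret}, \eqref{line} and \eqref{poly} into account, along every trajectory in the supports and for $t_0\le t\le T'$,
\begin{equation}\label{BZ}
\begin{gathered}
m_2\nabla^2\Phi(e,e')=B'+Z,\\
|B|\le C_*+CL,\qquad\int|Z|\,d\lambda_2\le C\tau L^2+C_*L .
\end{gathered}
\end{equation}

\subsection{The Deviation of Trajectories}

In the parallel frame, the deviation $\mathbf z$ of neighbouring solutions of \eqref{mot} obeys $\mathbf z''=M\mathbf z$. The matrix $M$ equals $m_2\nabla^2m_2$ plus bounded terms, which come from the curvature and from $\nabla m_2\otimes\nabla m_2$. So $M=B'+Z$, with matrices satisfying the bounds \eqref{BZ}.

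Put $\mathbf w=\mathbf z'-B\mathbf z$. Then
\[
\mathbf z'=\mathbf w+B\mathbf z,\qquad \mathbf w'=(Z-B^2)\mathbf z-B\mathbf w .
\]
In either direction of time, $L|\mathbf z|+|\mathbf w|$ grows at most by the factor
\[
\exp\int\Bigl(L+|B|+\frac{|Z|+|B|^2}L\Bigr)d\lambda_2\le C_*e^{C\tau L}=C_*N^{C\tau}.
\]
Since $E\ge E_0$ and $\nabla\Phi$ is bounded, passing from fixed $\lambda$ to fixed $t$ costs a bounded factor. The function $f$ is constant on trajectories, and the kinetic equation expresses $\partial_tf$ through $\nabla_{x,p}f$. Hence
\[
N\le C_*(\ln N)^2N^{C\tau}.
\]
We choose $\tau\le1/(2C)$ and obtain $N\le C_*$. By \eqref{poly}, $\nabla^2\Phi$ is bounded too. By Section \ref{local} the solution extends beyond $T$, which is a contradiction.

So the infimum of $E$ on the supports over $t<T$ is zero. By \eqref{dE} and part (i), $E^2$ is uniformly Lipschitz in $t$ along trajectories. As a function of time and of the initial point, it therefore extends continuously to the compact sets $[0,T]\times\operatorname{supp}f_A(0)$. It is positive for $t<T$, so it vanishes at $t=T$ on some trajectory. This proves (ii) and completes the proof of Theorem \ref{main}.

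\section{The Consequences for the Macroscopic Theory}

\subsection{The Global Solutions}

For a regular solution, the particle flux $\int P^if\,dP_0$ of \cite{I}, the energy-momentum tensor and the scalar charge density are smooth across $\{m=0\}$. The transport equations of \cite{II} therefore hold there pointwise.

Suppose that a one-parameter group of isometries, with generator $\xi$, preserves $t$ and the initial data. By uniqueness it preserves the solution, so $\xi m=0$, and $(\xi,P)$ is an integral of \eqref{mot}. On compact subsets of $X$ we have $|(\xi,P)|\le CE$. If $(\xi,P)\ne0$ on the compact initial supports, then $E$ stays bounded away from zero on finite time intervals. Also $E\ge\nu_A$ in all cases. Thus we obtain:

\begin{theorem}
The solution of Theorem \ref{main} exists for all $t\ge0$, for data of any size, in each of the following cases:

{\rm(a)} the data are invariant under a one-parameter group of isometries preserving $t$, and $(\xi,P)\ne0$ on the initial supports of the $f_A$;

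{\rm(b)} all $\nu_A$ are positive (no symmetry is assumed).
\end{theorem}

Case (a) includes axisymmetric systems of particles with nonzero angular momentum in Minkowski space or in the Kerr exterior. The masses may vanish and change sign arbitrarily.

\subsection{The Singularity at the Vertex}

Alternative (ii) cannot be removed. On the flat spacetime $\mathbb R\times(\mathbb R/2\pi\mathbb Z)^3$ take one field, $W=0$, and two sorts with $m=\Phi$, $\nu=0$. Let $f^0(p)\ge0$ be smooth and compactly supported, with $f^0(0)>0$. Put $E=\sqrt{\Phi(t)^2+|p|^2}$ and
\[
f_\pm=\frac12\Bigl[1\pm\sin\Bigl(x^1-p^1\int_0^t\frac{dt'}E\Bigr)\Bigr]f^0(p),\qquad
\frac{d^2\Phi}{dt^2}=-\Phi\int\frac{f^0}E\,d^3p ,
\]
with $\Phi=1$ and $d\Phi/dt=-1$ at $t=0$. Since $f_++f_-=f^0$, this is a regular solution of \eqref{sys} while $\Phi>0$.

The function $\Phi$ is concave there and has a bounded derivative. So it vanishes at some $T\le1$, and $\Phi\le C(T-t)$. At $x^1=0$, $p=0$,
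\[
\frac{\partial f_+}{\partial p^1}=\frac12\frac{\partial f^0}{\partial p^1}(0)-\frac{f^0(0)}2\int_0^t\frac{dt'}\Phi\longrightarrow-\infty\qquad(t\to T).
\]
The solution therefore has no $C^1$ continuation.

Let us note the limits of these results. The metric is prescribed, and phantom fields, whose energy is indefinite, are not covered. Whether a solution can be continued uniquely in a weaker class after a particle has reached the vertex remains open.

\begin{thebibliography}{99}
\bibitem{I} Yu.G. Ignat'ev, Nonminimal macroscopic models of a scalar field based on microscopic dynamics. I, arXiv:1504.02768.
\bibitem{II} Yu.G. Ignat'ev, Nonminimal macroscopic models of a scalar field based on microscopic dynamics. II, arXiv:1504.03649.
\bibitem{III} Yu.G. Ignat'ev, Collisionless self-gravitating statistical systems of scalar interacting particles, arXiv:1509.06038.
\bibitem{Casado} A. Casado-Turri\'on, P.B. Ferraz, M. Kar\v{c}iauskas and J.J. Terente D\'iaz, arXiv:2611.26585.
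\bibitem{KRST} M. Kunzinger, G. Rein, R. Steinbauer and G. Teschl, Commun. Math. Phys. {\bf238}, 367 (2003); Electron. J. Differential Equations {\bf2005}, No.~01.
\bibitem{Calogero} S. Calogero, Commun. Math. Phys. {\bf266}, 343 (2006); arXiv:math-ph/0507030.
\bibitem{OpenAI} OpenAI, Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system, preprint (2026), github.com/openai/math.
\bibitem{Bigorgne} L. Bigorgne, arXiv:1712.09698, Section 8.
\bibitem{GS} R.T. Glassey and W.A. Strauss, Arch. Rational Mech. Anal. {\bf92}, 59 (1986).
\bibitem{Jorgens} K. J\"orgens, Math. Z. {\bf77}, 295 (1961).
\bibitem{Pallard} C. Pallard, Indiana Univ. Math. J. {\bf54}, 1395 (2005).
\bibitem{DL} R.J. DiPerna and P.-L. Lions, Commun. Pure Appl. Math. {\bf42}, 729 (1989).
\bibitem{KS} S. Klainerman and G. Staffilani, Commun. Pure Appl. Anal. {\bf1}, 103 (2002).
\bibitem{BS} A.N. Bernal and M. S\'anchez, Commun. Math. Phys. {\bf257}, 43 (2005).
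\bibitem{BGP} C. B\"ar, N. Ginoux and F. Pf\"affle, {\it Wave Equations on Lorentzian Manifolds and Quantization} (EMS, Z\"urich, 2007); arXiv:0806.1036.
\end{thebibliography}

\end{document}
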